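\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Nonexistence of suitable weak solutions to the three-dimensional Navier-Stokes-Maxwell equations in the energy space}
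\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the incompressible Navier-Stokes-Maxwell equations with Ohm's law in $\R^3$ cannot be solved for all finite-energy data in the class of suitable weak solutions, that is, of Leray solutions satisfying the local energy inequality. More precisely, there is an arbitrarily small, compactly supported, square integrable electromagnetic field for which no such solution exists on any time interval. The fluid starts from rest and there is no external force. The datum is a sum of high-frequency waves placed along a Kakeya-type family of light rays. Some of them make the fluid amplify the others, in infinitely many stages accumulating at the initial time. Every stage must end with a definite amount of wave energy, and the local energy inequality shows that this energy cannot be accounted for by a square integrable field.
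\end{abstract}

\noindent\textbf{Keywords:} Navier-Stokes-Maxwell, suitable weak solutions, nonexistence, defect measures, Brinkman force, Kakeya sets.

\smallskip
\noindent\textbf{Mathematics Subject Classification:} 35Q35, 35Q60, 35A01, 35D30, 76W05.

\section{Introduction}

\subsection{The system}

A viscous incompressible conducting fluid filling $\R^3$ is described, together with its electromagnetic field, by the Navier-Stokes-Maxwell equations
\begin{equation}\label{NSM}\tag{NSM}
\left\{
\begin{aligned}
\partial_t v+v\cdot\nabla v+\nabla\pi&=\Delta v+j\times B,\\
\partial_t E-\nabla\times B&=-j,\\
\partial_t B+\nabla\times E&=0,\\
E+v\times B&=j,\\
\dv v=\dv B&=0.
\end{aligned}
\right.
\end{equation}
Here $v$ is the velocity, $\pi$ the pressure, $F:=(E,B)$ the electromagnetic field and $j$ the current. We take the viscosity, the conductivity and the speed of light equal to one. A derivation from kinetic theory can be found in \cite{ASR}. Smooth solutions satisfy
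\[
\frac12\frac{d}{dt}\|(v,F)\|_{L^2}^2+\|\nabla v\|_{L^2}^2+\|j\|_{L^2}^2=0 .
\]
When $F=0$, this identity leads to the global weak solutions of Leray \cite{Leray}. They can be chosen to satisfy the energy inequality locally as well \cite{Scheffer,CKN}. The corresponding notion for \eqref{NSM} is the following.

\begin{definition}\label{def}
Let $T>0$ and $(v_0,F_0)\in L^2$. A \emph{suitable weak solution} on $[0,T]$ is a distributional solution of \eqref{NSM} with these initial data such that
\[
v\in L^\infty_tL^2_x\cap L^2_tH^1_x,\qquad F\in L^\infty_tL^2_x,\qquad j\in L^2_tL^2_x,\qquad \pi=(-\Delta)^{-1}\dv(v\cdot\nabla v-j\times B),
\]
and
\begin{equation}\label{LEI}
\partial_t\frac{|v|^2+|F|^2}{2}+\dv\Big(\Big(\frac{|v|^2}{2}+\pi\Big)v+E\times B\Big)-\Delta\frac{|v|^2}{2}+|\nabla v|^2+|j|^2\le0 .
\end{equation}
The inequality is tested against nonnegative functions in $C_c^\infty([0,T)\times\R^3)$, with initial value $\frac12|(v_0,F_0)|^2$.
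\end{definition}

The pressure lies in $L^{5/3}_{t,x}+L^2_tL^{3/2,\infty}_x$ and the velocity in $L^{10/3}_{t,x}\cap L^4_tL^{3,1}_x$. Thus the fluxes in \eqref{LEI} are integrable, and \eqref{LEI} implies Leray's global energy inequality. Since $j\in L^2_{t,x}$, we have $F\in C([0,T];L^2)$ and Poynting's identity holds. Hence \eqref{LEI} is equivalent to
\begin{equation}\label{LEI2}
\mathfrak w(v,\pi):=\partial_t\frac{|v|^2}{2}+\dv\Big(\Big(\frac{|v|^2}{2}+\pi\Big)v\Big)-\Delta\frac{|v|^2}{2}+|\nabla v|^2\le v\cdot(j\times B)=j\cdot E-|j|^2 .
\end{equation}

\subsection{The state of the art}

\textbf{A. The case of one or two dimensions.} Masmoudi \cite{Masmoudi} proved global well-posedness in the plane for $v_0\in L^2$ and $F_0\in H^s$ with $s>0$. Estimates uniform in the speed of light were obtained by Ars\'enio and Gallagher \cite{AG}. For a one-dimensional compressible model, finite-energy weak solutions were recently constructed by Yu \cite{Yu1}.

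\textbf{B. The case of three dimensions.} Small data at the level of $\dot H^{1/2}$ give rise to global solutions, by the works of Ibrahim and Keraani \cite{IK} and of Germain, Ibrahim and Masmoudi \cite{GIM}. Their optimal decay is established in \cite{HIS}. In \cite{AG}, global weak solutions are built for arbitrary $v_0\in L^2$, provided that $F_0\in H^s$, $\frac12\le s<\frac32$, is small in $\dot H^s$ in terms of the energy. Kang, Lee and Nguyen \cite{KLN} added the Hall effect, which makes Ohm's law implicit, and proved global well-posedness for small data in $H^{s-1}\times H^s\times H^s$ with $s>\frac32$.

\textbf{C. The case of finite-energy data.} All the results of Part B propagate some regularity of $F$, because the energy bounds do not allow one to pass to the limit in $j\times B$. Compensated compactness does not help either \cite{AIM}. Whether Leray's theorem extends to \eqref{NSM} is recorded as an open problem in \cite{GIM,AG,KLN}, and again in \cite{HIS}. The closest negative result known to us is due to Yu \cite{Yu2} and concerns the linear Maxwell-Ohm system with a prescribed velocity. He constructs velocities tending to zero in $L^2_tH^{d/2}_x$, $d\in\{2,3\}$, which amplify a vanishing wave packet along one light ray and produce a defect in the Lorentz force. Those velocities are not required to solve the momentum equation, so the example leaves the solvability of \eqref{NSM} undecided.

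\subsection{Main result}

We show that the existence problem has a negative answer in the class of Definition \ref{def}.

\begin{theorem}[Nonexistence in the energy space]\label{main}
For every $\varepsilon>0$ there are compactly supported, divergence-free fields $E_0,B_0\in L^2(\R^3)$ with $\|(E_0,B_0)\|_{L^2}\le\varepsilon$ and the following property. For no $T>0$ does \eqref{NSM} have a suitable weak solution on $[0,T]$ with initial data $(0,E_0,B_0)$.
\end{theorem}

\begin{remark}
The scope of Theorem \ref{main} is as follows.
\begin{enumerate}
\item It concerns all suitable weak solutions, however they are obtained. In particular, no approximation scheme whose limits inherit \eqref{LEI} can produce solutions for all finite-energy data. Some assumption on $F_0$ beyond smallness in $L^2$, such as the one in \cite{AG}, is unavoidable for such schemes.
\item The proof uses the local form of the energy inequality. We do not exclude weak solutions which satisfy only the global inequality. For our datum, any such solution would have to violate \eqref{LEI} on every interval $[0,T]$, that is, to create energy locally.
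\item We make no claim about smooth data, nor about the solenoidal and Hall versions of Ohm's law considered in \cite{KLN}.
\end{enumerate}
\end{remark}

Section \ref{sec:stra} outlines the argument. Section \ref{sec:red} introduces a reduced system, and Section \ref{sec:lim} relates it to suitable weak solutions. Theorem \ref{main} is proved in Section \ref{sec:proof}. The technical lemmas are proved in the Appendix, Section \ref{sec:app}.

\section{Strategy of proof}\label{sec:stra}

Some of our estimates resemble the scheme of \cite{KLN}. There the current is not computed from Ohm's law but controlled through the dissipation. The Maxwell system is made linear by freezing its coefficients, and the estimates are closed by a bound on $v$ in $L^\infty_x$. That bound comes, as in \cite{IK,GIM}, from writing $v$ as a sum of Stokes flows, each driven by one piece of the force. We study the high-frequency part of an unknown solution. Its force is not known, but it obeys a dissipation inequality, and this is enough to bound the Stokes flow that it drives.

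$\bullet$ \emph{Waves.} A high-frequency wave with direction $\omega$, magnetic polarization $b$ and energy density $\rho$ exerts the force $-\rho(I-b\otimes b)(v-\omega)$. Along its rays, $\rho$ grows at the rate $v\cdot\omega-1$. This is standard geometric optics \cite{Rauch}, and the same growth law drives the example of \cite{Yu2}.

$\bullet$ \emph{Compression of rays.} We construct probability measures on light rays whose Stokes potential is large on a prescribed time interval and small outside it. This is an analogue for capacity of Besicovitch's construction \cite{Besicovitch}. Small copies of such a measure are inserted at the critical size of homogenization theory \cite{CM,Allaire,DGR}. They let the forces carried by the rays act strongly on the fluid at chosen times only.

$\bullet$ \emph{Amplification.} Small intense waves behave like obstacles with an anisotropic friction. Nesting $2n$ layers of compressed obstacles makes $v\cdot\omega$ exponentially large in $n$ on a family of rays, during an interval $I_n$ of length about $n^{-2}$. As in De Giorgi's example \cite{DG}, this exploits the absence of a maximum principle for systems. The intervals $I_n$ accumulate at $t=0$.

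$\bullet$ \emph{The contradiction.} To each $I_n$ we attach a very weak wave, called a seed. If nothing else is amplified during $I_n$, the seed is, so $I_n$ always ends with a definite amount of wave energy. But then $I_n$ also begins with much more energy than its seed has, namely the output of $I_{n+1}$. Thus the $n$-th seed carries at most a fraction $2^{-n}$ of the amplified energy. For an $L^2$ field, however, the seeds must account for all of it. The same logic underlies the failure of Peano's theorem in infinite dimensions \cite{Yorke,Godunov}.

$\bullet$ \emph{Arbitrary solutions.} The rays are arranged in flat discs moving at the speed of light. After $N$ stages, the rest of the datum is seen as a defect measure on finitely many discs. We make the first $N$ stages work for every dissipative force on these discs. A relative energy argument based on \eqref{LEI} then shows that the defect stays on the discs with bounded density.

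\section{The reduced system}\label{sec:red}

\subsection{Notation and definitions}

All times lie in $[0,1]$. We write $P_b:=I-b\otimes b$, and we call a vector horizontal if it is orthogonal to $e_3$. With $\mathbb P$ the Leray projection, let
\[
\cS g(t):=\int_0^te^{(t-\tau)\Delta}\mathbb Pg(\tau)\,d\tau .
\]
The Oseen kernel $\cK$ of $e^{t\Delta}\mathbb P$ satisfies $\cK(d^2t,dx)=d^{-3}\cK(t,x)$ and
\begin{equation}\label{kernel}
|\nabla^l\cK(t,x)|\le C_l(\sqrt t+|x|)^{-3-l},\qquad \int_0^\infty\cK(t,x)\,dt=K(x):=\frac1{8\pi}\Big(\frac{I}{|x|}+\frac{x\otimes x}{|x|^3}\Big).
\end{equation}
Since $t\le\sqrt t$, moving $x$ by a distance $t$ changes the first bound by a constant factor only. Hence, if $|g(t)|\le\bar\nu_t$ and $\bar\nu_t$ is a sum of measures translated at unit speed, then
\begin{equation}\label{pot}
|\nabla^l\cS g(t,x)|\le C\int|x-y|^{-1-l}\,d\bar\nu_t(y),\qquad l=0,1 .
\end{equation}
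A measure is called \emph{regular} if it has compact support and gives mass at most $Cr^2$ to balls of radius $r$. Let
\[
\cX:=C^{1/20}([0,1]\times\R^3)\cap L^\infty_t(H^1\cap W^{1,3})_x .
\]
By \eqref{kernel}-\eqref{pot}, $\cS g$ is bounded in $\cX$ when $\bar\nu_t$ is regular. Also, $\cS$ maps $L^\infty_tH^{-1/4}_x$ into $C^{1/20}_tH^{8/5}_x\subset\cX$.

Given $F_0\in C_c^\infty$ and a bounded $v$, we denote by $F[v]=(E,B)$ the solution of the linear system formed by the second, third and fourth lines of \eqref{NSM}. Its Lorentz force is $\cL[v]:=(E+v\times B)\times B$.

A \emph{frame} is a rotation $Q$, and its direction is $\omega:=Qe_3$. Along a ray $x+t\omega$ we use the relative velocity
\[
z(t,x):=Q^Tv(t,x+t\omega)-e_3 .
\]
The reduced system has two kinds of objects. Each has a frame and is translated with velocity $\omega$. The functions $\rho$ and $f$ below are evaluated along its rays.

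\begin{enumerate}
\item A \emph{wave} is given by a real $a\in C_c^\infty(\R^3)$ and a horizontal unit vector $b$. Its density is $\rho:=\frac12a^2\exp\int_0^tz_3$, and its force is $Qf\,dx$ with $f:=-\rho P_bz$.

\item A \emph{disc} $D$ is a closed flat disc orthogonal to $\omega$. It has a weight $\nu_D:=\varpi\mathcal H^2|_{D(t)}$ with $\varpi>0$ constant, and a mass bound $m>0$. A \emph{load} on $D$ is a pair of bounded functions $\rho\ge0$ and $f$ such that
\begin{equation}\label{load}
\partial_t\rho=-f_3,\qquad |f|^2\le-\rho\,z\cdot f,\qquad \rho(0)\le m .
\end{equation}
Its mass is $\rho\nu_D$ and its force is $Qf\nu_D$.
\end{enumerate}
Waves satisfy the first two relations in \eqref{load} as well. These imply $|f|\le\rho|z|$ and $|\partial_t\rho|\le|z|\rho$. A disc may also have a \emph{law}, which restricts its loads along almost every ray. We use upper bounds on $\rho$ and the two laws
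\begin{align*}
\mathsf A_J(\Gamma,h):&\qquad |f+\Gamma z|\le h|z|\quad\text{for }t\in J,\\
\mathsf B(r,\kappa,\alpha):&\qquad \kappa\,r(t)|f|^2\le-z\cdot f\quad\text{and}\quad\rho(t)\ge\kappa\alpha\exp\int_0^t(z_3+rf_3)\,d\tau .
\end{align*}
Here $J$ is an interval, $\Gamma$ is a matrix, $r\ge0$ is continuous and $h,\kappa,\alpha>0$. For given $z$, all these conditions, including \eqref{load}, are convex in $(\rho,f)$. They are preserved when $z$ converges uniformly and $(\rho,f)$ converges weakly-$*$.

A \emph{configuration} is a finite family of waves and discs whose supports are pairwise disjoint at each time. Let $\delta>0$ be a small constant. A \emph{flow} on $[0,T]$, $0\le T\le1$, consists of a bounded continuous velocity $v$ and of loads obeying the laws, such that
\begin{equation}\label{flow}
v=\cS q+w,\qquad w:=\cS\Big(\cF[v]+\sum_DQf\nu_D\Big),\qquad\|q\|_{L^\infty_tH^{-1/4}_x}\le\delta .
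\end{equation}
Here $\cF[v]$ is the total force of the waves, and $q$ is otherwise arbitrary. We extend $v$ to $[0,1]$ by switching off all forces after $T$. A configuration is \emph{bounded} if the velocities of all its flows obey a common bound. They are then bounded in $\cX$. When we say that a strict inequality holds for a configuration, we mean that it holds for all its flows with a uniform margin.

\subsection{Refinements}

Let $s>0$ be a small constant. The letters $M$ and $G$ stand for matrices
\[
M=I+p\otimes p,\qquad G=P_b-\tfrac13\ell\otimes\ell,
\]
where $p,b,\ell$ are unit vectors, $p$ and $b$ are horizontal, and $\ell\perp b$. A \emph{pattern} is a probability measure $\mu_t$ made of finitely many horizontal discs with constant densities, which move with constant horizontal velocities and never meet. Given $R,\eta>0$, $M$ and $\chi\in C_c((0,1);[0,1])$, Lemma \ref{lem:pattern} provides a pattern with
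\begin{equation}\label{pattern}
|K*\mu_t-R\chi(t)M|\le\eta\qquad\text{on }\supp\mu_t .
\end{equation}

Let $D$ be a disc and let $\lambda>0$ be small. Take the squares contained in $D(0)$ of a plane grid of mesh $\lambda$. Let $x_i$ be their centers, $X_i(t):=x_i+t\omega$ and $d:=\varpi\lambda^2$. The \emph{cluster} of type $(R,\chi,M)$ at $x_i$ is defined as follows. A disc of the pattern with center $y+t\theta$, radius $l$ and density $\varpi'$ gives a disc with initial center $x_i+dQy$, radius $dl$ and density $\varpi'/d$. Its frame is $Q+O(d)$, with direction parallel to $Q(e_3+d\theta)$. The cluster has total weight $d$. In the variable $y=Q^T(x-X_i(t))/d$ it differs from the pattern by $O(d)$.

We use five ways of replacing $D$. The absolute constant $c_0>0$ is fixed in the proof below, and $s\le c_0/2$.
\begin{enumerate}
\item[(R1)] $D$ has law $\mathsf A_J(\epsilon G,2s\epsilon)$ and mass bound $m+\epsilon\Lambda$. We give it the law $\mathsf A_J(0,s\epsilon)$ and mass bound $m$. We add its translate by $-\lambda\omega$, with weight multiplied by $\epsilon$, law $\mathsf A_{[0,1]}(G,s)$ and mass bound $\Lambda$. The new disc is called an \emph{obstacle}.

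\item[(R2)] $D$ has law $\mathsf B(0,1,\alpha)$ and mass bound $m+\alpha$. We remove the law and give it mass bound $m$. We add a wave with the same frame, supported at distance between $\lambda$ and $2\lambda$ from $D$, with $a^2\le C/\lambda$ and $\frac12a^2\rightharpoonup\alpha\nu_D$ as $\lambda\to0$. This wave is called a \emph{seed}.

\item[(R3)] $D$ is an obstacle on which $|z|<\Lambda/4$, and $\Lambda\ge4/s$. We replace it by the waves with frame $Q$, with the vector $b$ of $G$, and with initial densities $\Lambda d^{-2}\phi(Q^T(x-x_i)/d)$. The profile $\phi$ is given by Lemma \ref{lem:cell}.

\item[(R4)] $D$ has law $\mathsf A_J(0,4\epsilon)$. We replace it by the clusters of type $(s/\epsilon,\chi,M)$, where $\supp\chi\subset J$. Their discs have the same mass bound and the law $\mathsf A_J(\epsilon G,2s\epsilon)$.

\item[(R5)] $D$ has law $\mathsf B(r+R\chi,\kappa,\alpha)$. We replace it by the clusters of type $(R,\chi,M)$. Their discs have the same mass bound, the law $\mathsf B(r,\kappa',\alpha)$ with $\kappa<\kappa'\le1$, and possibly an upper bound on $\rho$. We require that these conditions imply $R\chi|f|\le c_0|z|$.
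\end{enumerate}
In the last two cases the new loads satisfy
\begin{equation}\label{small}
\chi|Rf+\Gamma z|\le\beta|z|,\qquad|\Gamma|+\beta\le c_0,
\end{equation}
with $(\Gamma,\beta)=(sG,2s^2)$ in (R4) and $(\Gamma,\beta)=(0,c_0)$ in (R5).

\begin{proposition}\label{prop:ref}
Let $\cC$ be bounded, and let $\cC^\lambda$ be obtained from it by one of \textnormal{(R1)-(R5)}, with $\eta$ small enough. Then $\cC^\lambda$ is bounded, uniformly for small $\lambda$. Every sequence of flows of $\cC^\lambda$ on $[0,T^\lambda]$, $\lambda\to0$, has a subsequence converging to a flow of $\cC$ on $[0,\lim T^\lambda]$ in the following sense.
\begin{enumerate}
\item[\textnormal{(}i\textnormal{)}] $v^\lambda\to v$ in $C_tL^2_{\mathrm{loc}}$ and $w^\lambda\to w$ in $C_tL^2$. Moreover, $\|w^\lambda(t)\|_{H^1}\le C$ and $\|\psi\nabla v^\lambda(t)\|_{L^2}\le C\|\psi\|_{H^1}$ for all $\psi\in H^1$.
\item[\textnormal{(}ii\textnormal{)}] $v^\lambda-v\to0$ uniformly on the objects other than $D$, and also on the new objects in \textnormal{(R1)-(R2)}. At each time the masses of the other objects converge weakly, and the total mass of the objects replacing $D$ converges weakly to $\rho\nu_D$.
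\item[\textnormal{(}iii\textnormal{)}] In \textnormal{(R4)-(R5)}, let $z$ be a limit of values of $z^\lambda$, taken at times tending to $t$ on clusters with $x_i\to x$. Let $Z$ be the relative velocity of the limit flow at $(t,x)$. Then $|z|\le2|Z|$ and
\begin{equation}\label{transfer}
|z-Z+\chi(t)M\Gamma Z|\le\big(C_0(\beta+|\Gamma|^2)\one_{\chi(t)>0}+C\eta\big)|Z| ,
\end{equation}
where $C_0$ is absolute and $C$ does not depend on $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The proof has six steps.

\textbf{Step 1: A bootstrap assumption.} Let $C_*$ bound the flows of $\cC$. We first consider flows with $|v^\lambda|\le C_1$ on $[0,T^\lambda]$, where $C_1$ does not depend on $\eta$ or $\lambda$. Their loads are uniformly bounded. We prove $(i)$-$(iii)$ for them, together with $\limsup\sup_{t\le T^\lambda}\|v^\lambda(t)\|_{L^\infty}\le C_2$, where $C_2$ does not depend on $C_1$. Taking $C_1>C_2$ then gives the proposition, since a flow exceeding $C_1$ could be stopped when its supremum first equals $C_1$.

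We extract a subsequence along which $T^\lambda$, $q^\lambda$ and all forces converge, the latter two weakly-$*$. In (R1)-(R2) the forces are dominated by uniformly regular measures. So $v^\lambda$ is bounded in $\cX$ and converges locally uniformly, and $w^\lambda=O(|x|^{-3})$ at infinity. The limit load on $D$ is the sum of the two limit loads, and it obeys the original law. This settles these two cases.

\textbf{Step 2: The field away from the inclusions.} In (R3)-(R5), call the wave or cluster at $x_i$ an inclusion. Let $g_i$ be its force, $w_i:=\cS g_i$, and let $B_i$ be the ball of radius $\lambda/4$ about $X_i(t)$. By \eqref{kernel}-\eqref{pot} and scaling,
\begin{equation}\label{wi}
|w_i|\le\frac{Cd}{d+|x-X_i|},\qquad\|w_i\|_{L^2}\le Cd,\qquad\|\nabla w_i\|_{L^2}^2\le Cd,\qquad\|\nabla w_i\|_{L^3}\le C .
\end{equation}
Outside $B_i$, the bounds \eqref{kernel} allow us to replace $|g_i|$ by a multiple of the weight of the $i$-th square. Hence the times in $[t-\tau_0,t]$ contribute at most $C\sqrt{\tau_0}$ to $\sum_i\one_{B_i^c}w_i(t)$. For the earlier times the kernel is bounded and uniformly continuous. It follows that $w^\lambda-\sum_i\one_{B_i}w_i\to w$ uniformly. Therefore
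\[
v^\flat:=v^\lambda-\sum_i\one_{B_i}w_i\to v\quad\text{locally uniformly}.
\]
Together with \eqref{wi} and the decay at infinity, this gives the convergence of the velocities in $(i)$ and $(ii)$. The laws of the other objects pass to the limit.

In the same way, $\sum_i\one_{B_i^c}|\nabla w_i|\le C|\cdot|^{-2}*\nu_D$, which lies in $L^2\cap L^3$. By \eqref{wi} and the Poincar\'e-Sobolev inequality,
\[
\sum_i\int_{B_i}|\nabla w_i|^2\psi^2\,dx\le C\sum_i\big(\|\nabla\psi\|_{L^2(B_i)}^2+d\lambda^{-3}\|\psi\|_{L^2(B_i)}^2\big)\le C\|\psi\|_{H^1}^2,
\]
because $d\lambda^{-3}=\varpi/\lambda$ and the balls lie in a slab of width $\lambda$. Also $\sum_i\|\nabla w_i\|_{L^2}^2\le C$. This proves the bounds in $(i)$.

\textbf{Step 3: One inclusion.} Follow a sequence of inclusions with $x_i\to x$, and let $Z(t):=Q^Tv(t,x+t\omega)-e_3$. In the variable $y$, the force divided by $d$ is $Qf^\lambda\mu^\lambda_t+O(d)$ with $f^\lambda$ bounded. Here $\mu^\lambda_t=\mu_t=\phi\,dy$ in (R3), while in (R4)-(R5) the measures $\mu_t^\lambda$ are uniformly regular and tend to the pattern. On the inclusion, $z^\lambda=Z+W^\lambda+o(1)$ uniformly, where
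\begin{equation}\label{W}
W^\lambda(t,y):=Q^Tw_i(t,X_i+dQy)=\int_0^{t/d^2}\!\!\int\cK(\tau,y-y'+d\tau e_3)\,(f^\lambda\mu^\lambda)(t-d^2\tau,dy')\,d\tau+O(d).
\end{equation}
The inner integral is $O(\min\{\tau^{-1/2},\tau^{-3/2}\})$. Let $f$ be a weak-$*$ limit of $f^\lambda$. Moving the kernel onto the test function, we see that $W^\lambda\to K*(f\mu_t)$, both in distributions and when tested against continuous multiples of $\mu_t^\lambda dt$.

Denote integration against $\mu^\lambda_t$ or $\mu_t$ by a bar, and let $\cP(t)\ge0$ be a weak-$*$ limit of $-\overline{z^\lambda\cdot f^\lambda}$. The Cauchy-Schwarz inequality and \eqref{load} give $|\bar f|^2\le\bar\rho\,\cP$ and $\partial_t\bar\rho=-\bar f_3$. Next we divide the identity $\int w_i\cdot g_i=\frac12\frac d{dt}\|w_i\|_{L^2}^2+\|\nabla w_i\|_{L^2}^2$ by $d$. By \eqref{wi} and lower semicontinuity,
\begin{equation}\label{passive}
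-Z\cdot\bar f\ge\cP+\int f\cdot K*(f\mu_t)\,d\mu_t\ge\cP .
\end{equation}
Thus $(\bar\rho,\bar f)$ satisfies \eqref{load} with velocity $Z$.

\textbf{Step 4: Clusters.} We have $\operatorname{tr}K(y)=1/(2\pi|y|)$. Hence \eqref{pattern} gives $\int|y-y'|^{-1}d\mu_t(y')\le C'(R\chi(t)+\eta)$ on the support, where $C'$ denotes absolute constants. The same holds for every $y$, by comparison with the nearest point of the support.

Fix $t$, and let $e$ be the supremum of $|z-Z(t)|$ over the limits $z$ in $(iii)$ along our sequence of clusters. Near time $t$ we have $|f^\lambda|\le C(|Z|+e)+o(1)$. If $\chi(t)=0$, then \eqref{W} gives $e\le C\eta(|Z|+e)$. If $\chi(t)>0$, then $t>0$, and by \eqref{small}
\[
R\chi(t)\,|f^\lambda+R^{-1}\Gamma Z|\le|\Gamma|e+\beta(|Z|+e)+o(1).
\]
Inserting this in \eqref{W} and using \eqref{kernel} and \eqref{pattern}, we find
\[
|z-Z+\chi M\Gamma Z|\le C'\big(|\Gamma|e+\beta(|Z|+e)\big)+C\eta(|Z|+e).
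\]
For small $c_0$ and $\eta$ this gives first $e\le(C'(|\Gamma|+\beta)+C\eta)|Z|\le|Z|$, and then \eqref{transfer}. The same estimates at an arbitrary $y$ bound all limits of $|W^\lambda|$ by $C'|Z|$.

In (R4) we get $|\bar f|\le2\epsilon\cdot2|Z|$ on $J$, which is the law of $D$. In (R5), the laws of the new discs give $\kappa'r|\bar f|^2\le\cP$ and $\overline{|f|^2}\le C\cP$. Since $K$ is positive definite and $M\ge I$,
\[
\int f\cdot K*(f\mu_t)\,d\mu_t\ge\int(2f-\bar f)\cdot(K*\mu_t)\bar f\,d\mu_t\ge R\chi|\bar f|^2-C\eta\cP .
\]
By \eqref{passive}, $-Z\cdot\bar f\ge\kappa(r+R\chi)|\bar f|^2$ for small $\eta$. Furthermore, $\overline{z^\lambda}\rightharpoonup Z+R\chi M\bar f+O(\eta)$ and $(M\bar f)_3=\bar f_3$. Jensen's inequality therefore yields
\[
\bar\rho(t)\ge\kappa'\alpha\,e^{-C\eta}\exp\int_0^t\big(Z_3+(r+R\chi)\bar f_3\big)\,d\tau .
\]
So the law of $D$ holds in this case too.

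\textbf{Step 5: Waves.} In (R3), $f^\lambda=-\Lambda e^{\psi^\lambda}P_bz^\lambda$ with $\psi^\lambda:=\int_0^tz_3^\lambda$. By \eqref{pot}, $W^\lambda$ is uniformly Lipschitz in $y$, so $\psi^\lambda$ converges uniformly along a subsequence. The limit solves \eqref{cell}. As long as $|Z|\le\Lambda/4$, Lemma \ref{lem:cell} gives the law of $D$, and also $\psi^\lambda\le1$ for small $\lambda$. Lemma \ref{lem:brink} then bounds $|w_i|$ by $C\sup|v^\flat-\omega|$, with $C$ independent of $C_1$.

\textbf{Step 6: Conclusion.} Regard the averages $(\bar\rho,\bar f)$ of the inclusions as functions on $D$ which are constant on each square. Their weak-$*$ limit gives the limit mass and force on $D$. At almost every $x$ it is the barycenter of a Young measure carried by the limits of Step 3. By convexity, it obeys \eqref{load} and the law of $D$. Hence $v$ is a flow of $\cC$. In (R3) this argument applies up to the first time at which $\sup_D|Z|=\Lambda/4$, and by hypothesis there is no such time. Finally, $|v|\le C_*$, so $|v^\flat|\le C_*+C\delta+o(1)$. Steps 4 and 5 now give the constant $C_2$.
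\end{proof}

\section{Limits of suitable weak solutions}\label{sec:lim}

Let $\cC$ be a bounded configuration whose discs have no law and a common mass bound $m$. Let $\nu_t$ be their total weight. Let $F_0\in C_c^\infty$ be divergence-free, and assume that every flow satisfies
\begin{equation}\label{consistent}
\sup_{0\le t\le T}\big\|\cL[v]-\cF[v]-\dv(v\otimes v)\big\|_{H^{-1/4}}\le\tfrac34\delta .
\end{equation}

\begin{proposition}\label{prop:lim}
Let $F_k'=(E_k',B_k')$ be divergence-free fields, bounded in $L^2$, such that for some $m'\le m$
\begin{equation}\label{tail}
\big(\tfrac12|F_k'|^2,\ E_k'\times B_k'\big)\rightharpoonup m'(1,\omega)\nu_0 .
\end{equation}
Let $(v_k,F_k)$ be suitable weak solutions on $[0,T]$, $T\le1$, with data $(0,F_0+F_k')$. Then there is a flow of $\cC$ on $[0,T]$ such that, along a subsequence and for every $t\in[0,T]$,
\[
F_k(t)\rightharpoonup F[v](t),\qquad\tfrac12|F_k(t)-F[v](t)|^2\rightharpoonup\rho(t)\nu_t .
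\]
\end{proposition}

\begin{proof}
The proof has four steps.

\textbf{Step 1: Defect measures.} Since $\nu_0$ is singular, $F_k'\rightharpoonup0$. By the energy inequality and the Aubin-Lions lemma, we may assume that $v_k\to v$ in $L^3_{\mathrm{loc}}$ and in $L^2_tL^4_{\mathrm{loc}}$, that $j_k\rightharpoonup j$, and that $F_k(t)\rightharpoonup F(t)$ for all $t$. The limit satisfies Maxwell's equations and Ohm's law. Put $\Psi_k:=F_k-F$ and $J_k:=j_k-j$, and let
\[
|J_k|^2\rightharpoonup\mathfrak d,\qquad J_k\times(B_k-B)\rightharpoonup\mathfrak g,\qquad-J_k\cdot(E_k-E)\rightharpoonup\mathfrak h .
\]
Then $v$ solves the Navier-Stokes equations with force $j\times B+\mathfrak g$, whose total variation in $x$ belongs to $L^2_t$. The pressures converge weakly to the corresponding pressure $\pi$. Extending by zero to $t<0$, we obtain from \eqref{LEI2}
\begin{equation}\label{wlim}
\mathfrak w:=\mathfrak w(v,\pi)\le v\cdot(j\times B)-\mathfrak h-\mathfrak d .
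\end{equation}
In particular, $\mathfrak w$ is a Radon measure.

\textbf{Step 2: Transport along rays.} We use H-measures \cite{Tartar,Gerard}, as is done in \cite{FM} for the wave equation. A weakly null sequence in $L^2$ has a subsequence along which the quadratic form of every compactly supported pseudodifferential operator of order zero converges. The limit is the integral of the principal symbol against a nonnegative matrix-valued measure on $\R^3\times\mathbb S^2$.

Write $\partial_t\Psi_k+\mathbb A(\nabla)\Psi_k=(-J_k,0)$, where $\mathbb A(\xi)(E,B):=(-\xi\times B,\xi\times E)$. Let $\Pi_\iota$ be the Fourier multiplier projecting onto the eigenvalue $\iota|\xi|$, $\iota\in\{0,\pm1\}$. For a scalar self-adjoint operator $A$ as above,
\[
\frac d{dt}\langle A\Pi_\iota\Psi_k,\Pi_\iota\Psi_k\rangle=\iota\big\langle i[|\nabla|,A]\Pi_\iota\Psi_k,\Pi_\iota\Psi_k\big\rangle-2\operatorname{Re}\big\langle A\Pi_\iota\Psi_k,\Pi_\iota(J_k,0)\big\rangle .
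\]
The right-hand side is bounded in $L^2_t$, so one subsequence serves for all $t$. Take half the trace of the H-measure of $\Pi_\iota\Psi_k(t)$, push it forward by $\theta=\iota\xi/|\xi|$, and sum over $\iota$. We obtain measures $\mathfrak m_t(dx,d\theta)$ with
\[
\partial_t\mathfrak m+\theta\cdot\nabla_x\mathfrak m=\mathfrak h' ,
\]
and $\mathfrak h'\ll\mathfrak m_t\,dt$ by the Cauchy-Schwarz inequality. After integration in $\theta$, $\mathfrak m_t$ becomes the limit of $\frac12|\Psi_k(t)|^2$ and $\mathfrak h'$ becomes $\mathfrak h$. For divergence-free fields the limit of the Poynting vector is $\int\theta\,\mathfrak m(\cdot,d\theta)$. So \eqref{tail} says that $\mathfrak m_0$ is $m'\nu_0$, carried by $\theta=\omega$.

Label rays by $(x-t\theta,\theta)$. In these variables $\mathfrak m_t\le\mathfrak n:=\mathfrak m_0+\int_0^T|\mathfrak h'|$. Hence $\mathfrak m_t=u(t)\mathfrak n$ and $\mathfrak h'=\partial_tu\,\mathfrak n\,dt$, with $u$ absolutely continuous in $t$. View $\nu$ as a measure on rays, and split $\mathfrak n$ into its absolutely continuous and singular parts with respect to $\nu$. A ray which does not belong to a disc meets it at most once. So in space-time this splitting is the Lebesgue decomposition with respect to $\nu_t\,dt$. Marking singular parts by ``off'', we get
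\[
\mathfrak m_t=\rho\nu_t+\mathfrak m_t^\off,\quad\mathfrak h=\partial_t\rho\,\nu_t\,dt+\mathfrak h^\off,\quad\mathfrak g=Qf\nu_t\,dt+\mathfrak g^\off,\quad\mathfrak d=\vartheta\nu_t\,dt+\mathfrak d^\off .
\]
Here $\rho(0)=m'$, and the total mass of $\mathfrak m_t^\off$ is $\|\mathfrak m_t^\off\|=\mathfrak h^\off([0,t]\times\R^3)$.

\textbf{Step 3: The defect on the discs.} Let $\zeta:=\omega\cdot x-t-\mathrm{const}$ vanish on a given disc. For any field,
\[
|F|^2-2\omega\cdot(E\times B)=|E+\omega\times B|^2+(\omega\cdot B)^2 .
\]
Test Poynting's identity for $\Psi_k$ with a bounded increasing function of $\zeta/\epsilon$. It shows that the integral of this expression for $\Psi_k$ over $\{|\zeta|<\epsilon\}$ is $O(\epsilon)$, uniformly in $k$. Its limit therefore does not charge $\{\zeta=0\}$. On that hyperplane we may thus replace $E_k-E$ by $-\omega\times(B_k-B)$, and $\frac12|\Psi_k|^2$ by $|B_k-B|^2$. This gives $\partial_t\rho=-f_3$ and $|f|^2\le\rho\vartheta$.

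By Lemma \ref{lem:trace}, the density of $\mathfrak w$ with respect to $\nu_t\,dt$ is $v\cdot Qf$. So \eqref{wlim} gives $\vartheta\le-z\cdot f$. Thus $(\rho,f)$ satisfies \eqref{load}, although it is not yet known to be bounded. Using \eqref{wlim} only for the singular part of $\mathfrak w$ and integrating, we find for almost every $t$
\begin{equation}\label{energy}
\frac12\|v(t)\|_{L^2}^2+\|\mathfrak m_t^\off\|+\int_0^t\|\nabla v\|_{L^2}^2\,d\tau+\mathfrak d^\off([0,t]\times\R^3)\le\int_0^t\!\!\int v\cdot(j\times B)\,dx\,d\tau+\int_0^t\!\!\int v\cdot Qf\,d\nu\,d\tau .
\end{equation}

\textbf{Step 4: Relative energy.} Let $H-3$ bound the flows of $\cC$. Set $\rho_*(t):=me^{H^2t}$ and $\mathcal N:=\{|z|\le H,\ \rho\le\rho_*\}$. The function $\one_{\mathcal N}f$ is bounded. The map $v\mapsto\cL[v]-v\cdot\nabla v$ is Lipschitz from bounded sets of $\cX$ to $L^\infty_tL^2_x$. So a contraction argument gives a local solution of
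\[
\tilde v=\cS\big(\one_{\mathcal N}Qf\nu+\cL[\tilde v]-\tilde v\cdot\nabla\tilde v\big),
\]
which continues as long as it is bounded in $\cX$. Let $\tilde F:=F[\tilde v]\in L^\infty_tH^1_x$, with current $\tilde j$. Let $\tilde q$ be the expression inside the norm in \eqref{consistent} for $\tilde v$. It is continuous in time with values in $H^{-1/4}$. We work on the maximal interval on which $\tilde v$ exists, $|\tilde v|\le H-2$ and $\|\tilde q\|_{H^{-1/4}}\le\delta$.

Put $V:=v-\tilde v$. Since $\tilde v$ is bounded, uniformly continuous and in $L^2_tH^1_x$, a mollification in $x$ justifies the computation of $\frac d{dt}\int v\cdot\tilde v$. Combining it with \eqref{energy} and with the energy identities for $\tilde v$ and $F-\tilde F$, we get
\[
\frac12\|(V,F-\tilde F)(t)\|_{L^2}^2+\|\mathfrak m_t^\off\|+\int_0^t\|(\nabla V,j-\tilde j)\|_{L^2}^2\,d\tau+\mathfrak d^\off([0,t]\times\R^3)\le I_1+I_2+I_3,
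\]
where
\begin{align*}
I_1&:=\int_0^t\!\!\int(V\cdot\nabla V)\cdot\tilde v+(j-\tilde j)\cdot\big(\tilde v\times(B-\tilde B)\big)+V\cdot\big(\tilde j\times(B-\tilde B)\big)\,dx\,d\tau\\
&\le\frac14\int_0^t\|(\nabla V,j-\tilde j)\|_{L^2}^2\,d\tau+C\int_0^t\|(V,B-\tilde B)\|_{L^2}^2\,d\tau;\\
I_2&:=-\int_{[0,t]\times\R^3}\tilde v\cdot d\mathfrak g^\off\le\frac12\mathfrak d^\off([0,t]\times\R^3)+C\int_0^t\|\mathfrak m_\tau^\off\|\,d\tau;\\
I_3&:=\int_0^t\!\!\int\one_{\mathcal N^c}(z-\tilde z)\cdot f\,d\nu\,d\tau .
\end{align*}
For $I_1$ we used $\tilde j\in L^\infty_tL^3_x$. By \eqref{load} and $|\tilde z|\le H-1$,
\[
(z-\tilde z)\cdot f+|f|\le-\rho^{-1}|f|^2+H|f|\le H^2\rho .
\]
Where $\rho>\rho_*$, this gives $(z-\tilde z)\cdot f+\partial_t(\rho-\rho_*)\le H^2(\rho-\rho_*)$. On the rest of $\mathcal N^c$ we have $|V|\ge1$, so $(z-\tilde z)\cdot f\le C|V|^2$. By the trace inequality,
\[
I_3+\int(\rho-\rho_*)_+(t)\,d\nu\le H^2\int_0^t\!\!\int(\rho-\rho_*)_+\,d\nu\,d\tau+C\int_0^t\|V\|_{L^2}\|\nabla V\|_{L^2}\,d\tau .
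\]
Gronwall's lemma yields $(v,F)=(\tilde v,\tilde F)$, $\mathfrak m^\off=0$ and $\rho\le\rho_*$. Hence $\mathcal N^c$ is negligible, and $v$ is a flow of $\cC$ with $q=\tilde q$. It follows that $|\tilde v|\le H-3$, that $\tilde v$ is bounded in $\cX$, and that \eqref{consistent} holds. The maximal interval is therefore $[0,T]$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
We build configurations $\cC_n$, $n\ge n_0$, by successive refinements. Discs which are not obstacles are called \emph{carriers}, and $\nu$ denotes their total weight.

\textbf{Step 1: The matrices.} Let
\[
e_\pm:=\frac{(1,\pm7,0)}{\sqrt{50}},\qquad p_\pm:=\frac{(1,\mp1,0)}{\sqrt2},\qquad b_\pm:=e_3\times e_\pm,\qquad\ell_\pm:=\frac{e_\pm+e_3}{\sqrt2},
\]
and let $M_\pm,G_\pm$ be the associated matrices. Let $(M_k,G_k)$ be $(M_+,G_+)$ for odd $k$ and $(M_-,G_-)$ for even $k$. Since $M_\pm e_\pm=(-2,\pm10,0)/\sqrt{50}$, we find
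\[
\mathsf T:=-M_+G_+-M_-G_-=\frac1{30}\begin{pmatrix}2&0&-2\sqrt2\\0&-70&0\\\sqrt2&0&-50\end{pmatrix}.
\]
The eigenvalues of $30\mathsf T$ are $\varrho:=\sqrt{672}-24>\frac32$, $-\sqrt{672}-24$ and $-70$. The right and left eigenvectors for $\varrho$ are $z_*:=(50+\varrho,0,\sqrt2)$ and $(50+\varrho,0,-2\sqrt2)$. Thus $z_*$ has a positive third component, and $-e_3$ has a positive coordinate along $z_*$ in an eigenbasis.

We claim that for small $s$ there are $\gamma>1$ and $c,C>0$ such that
\begin{equation}\label{chain}
|z^{0}+e_3|<s^2,\qquad|z^k-z^{k-1}+sM_kG_kz^{k-1}|<4C_0s^2|z^{k-1}|\quad(1\le k\le2n)
\end{equation}
implies $z_3^{2n}\ge c\gamma^n-C$. Indeed, $z^{2i+2}=(I+s\mathsf T)z^{2i}+O(s^2|z^{2i}|)$. Let $\xi_i$ be the coordinate of $z^{2i}$ along $z_*$, and let $u_i\xi_i$ be the size of the other two. By induction, $u_i$ stays bounded, $\xi_{i+1}\ge(1+s/20)\xi_i$ and $u_{i+1}\le(1-s)u_i+Cs^2$. So $u_i=O(s)$ for large $i$, which proves the claim. We fix such an $s$.

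\textbf{Step 2: Parameters and induction hypotheses.} Let $t_n:=1/(n+1)$ and $I_n:=[t_n,t_{n-1}]$, and let $J_n$ be the middle third of $I_n$. Put $\Lambda_n:=e^{C_3n}$, with the absolute constant $C_3$ of Step 3b. Starting from a small $m_{n_0}>0$, define for $n>n_0$ and $1\le k\le2n$
\[
\epsilon_{n,k}:=\Big(\frac s4\Big)^k\frac{m_{n-1}}{4\Lambda_n},\qquad R_n:=\frac2{s\epsilon_{n,2n}},\qquad m_n:=\frac1{4R_n},\qquad\alpha_n:=2^{-n}m_{n+1}.
\]
Then, with $C$ depending only on $s$,
\begin{equation}\label{param}
m_n+\alpha_n+\Lambda_n\sum_k\epsilon_{n,k}\le\frac{m_{n-1}}4,\qquad\alpha_nR_n\ge e^{-Cn}.
\end{equation}
We take $n_0$ large, depending only on $s$.

Stage $n$ of the construction leads from $\cC_{n-1}$ to $\cC_n$. We denote by $S_n(t)$ the union of the supports of the seeds created in this stage, and by $Y_n(t)$ their total mass. Each $\cC_n$ is bounded. All its discs are carriers, with no law and with mass bound $m_n$, and their total weight lies in $(\frac12,1]$. It comes with a divergence-free datum $F_0^n\in C_c^\infty$, which defines $F[v]$ and $\cL[v]$. We require the following for $n_0<i\le n$.
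\begin{enumerate}
\item[(H1)] On the carriers, $|z+e_3|<s^2$ for $t\le t_n$, and $|z|<\Lambda_i/4$ for $t\ge t_i$.
\item[(H2)] At all times, $\|\cL[v]-\cF[v]\|_{H^{-1/4}}<\delta/2$, $\|w\|_{H^{3/4}}<\delta$ and $\|w\otimes w\|_{H^{3/4}}<\delta^2$.
\item[(H3)] At all times, $2Y_i(t)<\int_{S_i(t)}|F[v](t)|^2dx+2^{-i}$.
\end{enumerate}
Since $H^{8/5}$ multiplies $H^{3/4}$, (H2) gives $\|v\otimes v\|_{H^{3/4}}\le C\delta^2$. We fix $\delta$ so small that (H2) implies \eqref{consistent} and that $|\cS q|\le s^2/2$ in \eqref{flow}. Let $\cC_{n_0}$ be a single disc of total weight one, and let $F_0^{n_0}:=0$. A continuity argument based on \eqref{pot} gives $\|w\|_{\cX}\le Cm_{n_0}$. So the hypotheses hold if $m_{n_0}$ is small.

We refine one disc at a time. By Proposition \ref{prop:ref} and Lemma \ref{lem:wkb}-$(i)$, the quantities in (H2)-(H3), formed with the waves of the completed stages, converge along convergent sequences of flows. So these strict inequalities survive each refinement if first $\eta$ and then $\lambda$ are small enough. The same is true of strict bounds on $z$ on closed sets of times where $\chi=0$, by \eqref{transfer}. Only finitely many such conditions are present at each refinement.

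\textbf{Step 3: Stage $n$.} Strengthening a law or lowering a mass bound only reduces the set of flows. We begin by lowering the mass bound of the carriers to the left-hand side of the first inequality in \eqref{param}.

\textbf{Step 3a: Amplification.} Choose $\chi$ supported in the interior of $J_n$ and equal to one outside a subset of $J_n$ of measure $4^{-n}|J_n|$. Impose on the carriers the law $\mathsf A_{J_n}(0,4\epsilon_{n,1})$. For $k=1,\dots,2n$, use the parameters $\epsilon_{n,k},M_k,G_k,\Lambda_n$ to apply (R4) to every carrier, then (R1) to every new disc, and then (R3) to every obstacle. This is consistent, since $s\epsilon_{n,k}=4\epsilon_{n,k+1}$. The hypothesis of (R3) follows from (H1) and from the fact that each value of $k$ at most doubles the bound on $|z|$ in $J_n$.

The resulting carriers have mass bound $m_n+\alpha_n$ and law $\mathsf A_{J_n}(0,2/R_n)$. On them,
\begin{equation}\label{ladder}
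|z|<2\cdot4^n\quad\text{on }J_n,\qquad|z+e_3|<s^2\quad\text{on }[0,t_{n-1}]\setminus\operatorname{int}J_n .
\end{equation}
By \eqref{transfer}, whenever $\chi(t)=1$ the value of $z$ is the last term of a sequence satisfying \eqref{chain}. Hence, along every ray of these carriers and for every flow defined up to $t_{n-1}$,
\begin{equation}\label{gain}
\int_0^{t_{n-1}}z_3\,dt\ge c\,n^{-2}\gamma^n-C .
\end{equation}

\textbf{Step 3b: Saturation.} Let $\tilde\chi$ be a piecewise linear function supported in the interior of $I_n$, equal to one on $J_n$ and monotone on each side of $J_n$. We replace the law of the carriers by the stronger law $\mathsf B(R_n\tilde\chi,\frac12,\alpha_n)$. We claim that now
\begin{equation}\label{output}
\rho(t_{n-1})\ge1/R_n=4m_n\qquad\text{on all carriers}.
\end{equation}
If this fails on a ray, then $\rho\le e^2/R_n$ between $J_n$ and $t_{n-1}$, because $|\partial_t\rho|\le2\rho$ there. Thus
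\[
\int_0^{t_{n-1}}R_n\tilde\chi f_3\,dt=\int_0^{t_{n-1}}R_n\tilde\chi'\rho\,dt\ge-e^2 .
\]
The law and \eqref{param} then give $\int_0^{t_{n-1}}z_3\le Cn$. This contradicts \eqref{gain} if $n_0$ is large.

We now remove the function $r=R_n\tilde\chi$ from the law by repeated use of (R5). Let $X:=60\cdot4^n$ and $\theta_i:=(1+c_0/2)^{-i}$ for $0\le i\le P$, where $P$ is the first index with $\theta_P\le c_0/(2X)$. Put $\theta_{P+1}:=0$ and $H:=4^{n+P+2}$. Since $P\le Cn$, we can fix $C_3$ so that $4H\le\Lambda_n$. Multiplying by the hat functions of mesh $1/(4H)$, we write $\tilde\chi=\sum_l\chi_l$.

We treat the functions $\chi_l$ from the latest to the earliest. For each of them and for $i=1,\dots,P+1$, we apply (R5) to all carriers with $R=(\theta_{i-1}-\theta_i)R_n$, $\chi=\chi_l$ and $M=M_+$. Along this finite sequence of steps we let $\kappa$ increase from $\frac12$ to $1$. Each step at most doubles the bound on $|z|$ where $\chi_l>0$, and at most two of the $\chi_l$ are positive at any time. So $|z|<H$ on $I_n$ throughout.

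It remains to check the requirement in (R5). For $i\le P$, the new law has $r\ge\theta_iR_n\chi_l$ and implies $r|f|\le2|z|$. As $R=\frac12c_0\theta_iR_n$, we get $R\chi_l|f|\le c_0|z|$.

For $i=P+1$ we add to the new law the bound $\rho\le2X/R_n$, up to the end of $\supp\chi_l$. It gives $R\chi_l|f|\le\theta_PR_n\chi_l\rho|z|\le c_0|z|$. After the refinement this bound is redundant. Indeed, before $\supp\chi_l$ we still have \eqref{ladder} and $r=R_n\tilde\chi$. There $\partial_t\rho\le2\rho+4^{n+1}/R_n$, so $\rho\le X/R_n$. On $\supp\chi_l$, which has length at most $1/(2H)$, $\rho$ grows at most by the factor $e^{1/2}<2$. By continuity in time, dropping the bound does not change the set of flows, and we drop it.

\textbf{Step 3c: Seeds and frequencies.} The carriers now have the law $\mathsf B(0,1,\alpha_n)$. We apply (R2) to each of them. This gives $\cC_n$, and (H1) holds.

Finally, for each wave created in this stage we add to the datum the field of Lemma \ref{lem:wkb}-$(ii)$. We do so one wave at a time, with sufficiently large frequencies. This defines $F_0^n$ and gives (H2)-(H3).

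\textbf{Step 4: Comparison of the seeds.} We record two more strict inequalities, to be maintained along with (H1)-(H3). Fix $n_0\le k<n$ and consider flows on $[0,t_k]$. On the current carriers, put
\[
\cG_n:=\exp\int_{t_n}^{t_k}z_3\,dt,\qquad\mathcal A_n:=\int\cG_n\,d\nu,\qquad\mathcal B_n:=\int\cG_n\,\rho(t_n)\,d\nu+\sum_{i>n}Y_i(t_k),
\]
where the sum runs over the seeds created so far. After stage $n$, (H1) gives $e^{-\Lambda_n}\le\cG_n\le e^{\Lambda_n}$. All later clusters have $\chi=0$ on $[t_n,1]$. So by Proposition \ref{prop:ref}, in each later refinement $\cG_n$ converges uniformly on the carriers, up to a factor $1+O(\eta)$.

When a seed of stage $n$ is created from $D$, its mass at time $t_k$ tends to $\alpha_n\int\cG_n\exp(\int_0^{t_n}z_3)\,d\nu_D$. Since $-2\le z_3\le0$ before $t_n$, we can ensure that from the end of stage $n$ onwards
\begin{equation}\label{Y1}
\tfrac1{10}\alpha_n\mathcal A_n<Y_n(t_k)<2\alpha_n\mathcal A_n .
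\end{equation}

Next, \eqref{output} for stage $n+1$ gives
\begin{equation}\label{Y2}
\mathcal B_n>\int\cG_n\,\sigma\,d\nu ,
\end{equation}
where $\sigma$ is constant on each carrier and at that point equals $3m_{n+1}$. In later refinements, new carriers inherit the value of $\sigma$. Under (R2)-(R5), both sides converge up to $O(\eta)$ by Proposition \ref{prop:ref}. For (R2), note that the mass of a seed at time $t_k$ is the integral of $\exp\int_{t_n}^{t_k}z_3$ against its density at time $t_n$.

Under (R1), the left-hand side loses the contribution of the obstacle. On the obstacle, $\rho\le\Lambda+2\sup|z|\le2\Lambda$. So \eqref{Y2} survives if we lower $\sigma$ by $2\Lambda\epsilon$ on the carrier concerned. By \eqref{param}, the total decrease over all stages $i\ge n+2$ is at most $m_{n+1}$. Hence $\mathcal B_n>2m_{n+1}\mathcal A_n$.

Together with \eqref{Y1}, this shows the following. For $k<n<N$, every flow of $\cC_N$ on $[0,t_k]$ satisfies
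\begin{equation}\label{key}
\frac{\alpha_ne^{-\Lambda_n}}{20}\le Y_n(t_k)\le2^{-n}\Big(\sum_{n<i\le N}Y_i(t_k)+e^{\Lambda_n}\int\rho(t_n)\,d\nu\Big).
\end{equation}

\textbf{Step 5: The initial datum.} Once $\cC_N$ is built, choose for $n\le N$ an open neighborhood $U_{N,n}$ of its carriers at time $t_n$, with $|U_{N,n}|\le2^{-N}$. By Proposition \ref{prop:lim} and a contradiction argument, there is $\tau_N>0$ with the following property. Let $F'$ be divergence-free. Suppose that $(\frac12|F'|^2,E'\times B')$ is within $\tau_N$ of $m'(1,\omega)\nu_0$ in the bounded Lipschitz distance, for some $m'\le m_N$. Let $n_0\le k<N$, and let $F$ be the field of a suitable weak solution on $[0,t_k]$ with data $(0,F_0^N+F')$. Then $\cC_N$ has a flow on $[0,t_k]$ such that, for $k<n\le N$,
\begin{equation}\label{shadow}
\begin{aligned}
\int_{S_n(t_k)}|F[v](t_k)|^2\,dx&\le\int_{S_n(t_k)}|F(t_k)|^2\,dx+2^{-N},\\
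\int\rho(t_n)\,d\nu&\le\int_{U_{N,n}}|F(t_n)|^2\,dx+2^{-N}.
\end{aligned}
\end{equation}

We define $F_0:=\lim_NF_0^N$. The data of the individual waves have disjoint supports, so their energies and Poynting vectors add. Each refinement moves the measure $(1,\omega)\nu_0$ as little as we wish. By (R1)-(R3) and Lemma \ref{lem:wkb}-$(ii)$, the waves of stage $n$ contribute a measure as close as we wish to
\[
\Big(\alpha_n+\Lambda_n\sum_k\epsilon_{n,k}\Big)(1,\omega)\nu_0 .
\]
By \eqref{param}, the sum of these coefficients over $n>N$ is at most $m_N$. We require the errors made in stage $n$ to be smaller than $2^{-n}\min_{N<n}\{\tau_N,m_N\}$, and the displacements of the supports to be summable. Then $F_0$ is divergence-free and compactly supported, and $\|F_0\|_{L^2}^2\le4m_{n_0}\le\varepsilon^2$ if $m_{n_0}$ is small. Moreover, $F'=F_0-F_0^N$ satisfies the hypothesis above for every $N$.

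\textbf{Step 6: The contradiction.} Suppose that a suitable weak solution with data $(0,F_0)$ exists on $[0,T]$, and fix $k\ge n_0$ with $t_k\le T$. For each $N>k$, take a flow of $\cC_N$ satisfying \eqref{shadow}, and let $Y_n^N$ be its seed masses at time $t_k$. By (H3) and \eqref{shadow},
\[
2Y_n^N\le\int_{S_n(t_k)}|F(t_k)|^2\,dx+2^{1-n}\qquad\text{for }k<n\le N .
\]
The sets $S_n(t_k)$ are disjoint and $F(t_k)\in L^2$, so the right-hand side is summable in $n$. Hence, along a subsequence, $(Y_n^N)_{n>k}$ converges in $\ell^1$ to some $(Y_n^\infty)_{n>k}$. Since $F(t_n)\in L^2$, the second line of \eqref{shadow} tends to zero as $N\to\infty$, for each fixed $n$. Passing to the limit in \eqref{key}, we obtain
\[
0<Y_n^\infty\le2^{-n}\sum_{i>k}Y_i^\infty\qquad\text{for all }n>k .
\]
Summing over $n$ gives $0<\sum_{n>k}Y_n^\infty\le2^{-k}\sum_{n>k}Y_n^\infty<\infty$, which is impossible.
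\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Appendix A: Compression of rays}

For an invertible matrix $A$, let $\mu_A$ be the image under $A$ of the uniform probability measure on $\mathbb S^2$. The function $K*\mu_A$ is continuous, and
\begin{equation}\label{ober}
K*\mu_A=\mathcal M(A):=\int K\,d\mu_A\qquad\text{on the ellipsoid }\{|A^{-1}y|\le1\}.
\end{equation}
This classical fact goes back to Oberbeck \cite{Oberbeck}. It follows from the formula $K(y)=\frac1{8\pi^2}\int_{\mathbb S^2}P_\theta\,\delta_0(\theta\cdot y)\,d\theta$, because the image of $\mu_A$ under $y\mapsto\theta\cdot y$ is uniform on $[-|A^T\theta|,|A^T\theta|]$.

Suppose that $A_h$ has columns $u,hu',hu''$, where $(u,u',u'')$ ranges over a compact set of bases. For $\zeta\in\mathbb S^2$ we have $|A_h\zeta|\ge c(|\zeta_1|+h)$, and $K(A_h\zeta)=K(u)/|\zeta_1|+O(h/\zeta_1^2)$ if $|\zeta_1|\ge h$. Since $\zeta_1$ is uniformly distributed on $[-1,1]$,
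\begin{equation}\label{needle}
\mathcal M(A_h)=K(u)\log(1/h)+O(1)\qquad\text{as }h\to0 .
\end{equation}

\begin{lemma}\label{lem:pattern}
For all $R,\eta>0$, $M=I+p\otimes p$ and $\chi\in C_c((0,1);[0,1])$, there is a pattern satisfying \eqref{pattern}.
\end{lemma}

\begin{proof}
Let $\mathfrak R$ be the set of continuous matrix functions $\mathsf R$ on $[0,1]$ such that, for every $\eta>0$, some pattern satisfies $|K*\mu_t-\mathsf R(t)|\le\eta$ on its support. This set is closed under uniform limits. By dilation, it is closed under positive multiples.
\begin{enumerate}
\item[1.] $\mathfrak R$ is closed under sums. Given patterns $\mu^1$ and $\mu^2$, put a grid of mesh $\lambda$ on each disc of $\mu^1$. Replace each square contained in the disc, of mass $d$, by a copy of $\mu^2$ which is dilated by $d$, has mass $d$ and moves with the square. For small $\lambda$ the copies are disjoint. On a given copy, its own potential equals $K*\mu_t^2$ by homogeneity. That of the other copies is a Riemann sum, which tends uniformly to $K*\mu_t^1$. It remains to normalize the total mass, which tends to one.

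\item[2.] Let $A(t)$ have columns $(t-t_0)p+\epsilon e_3$, $hp$ and $h\,e_3\times p$, with $\epsilon,h>0$. It is invertible for all $t$, and the points $A(t)\zeta$ move horizontally with constant velocities. Take $N$ asymptotically equidistributed points $\zeta\in\mathbb S^2$ with mutual distances at least $cN^{-1/2}$. At each $A(t)\zeta$ put a horizontal disc of mass $1/N$ and radius $c'N^{-1/2}$. For small $c'$ these discs form uniformly regular patterns, which tend to $\mu_{A(t)}$ as $N\to\infty$. So their potentials converge uniformly, and $\mathcal M(A(t))\in\mathfrak R$ by \eqref{ober}. By \eqref{needle}, $K((t-t_0)p+\epsilon e_3)\in\mathfrak R$.

\item[3.] By Riemann sums in $t_0$, the set $\mathfrak R$ contains
\[
\frac1{2\log(1/\epsilon)}\int\chi(t_0)\,K\big((t-t_0)p+\epsilon e_3\big)\,dt_0 .
\]
As $\epsilon\to0$, this tends uniformly to $\chi(t)K(p)=\chi(t)M/(8\pi)$.\qedhere
\end{enumerate}
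\end{proof}

\subsection{Appendix B: Waves as obstacles}

\begin{lemma}\label{lem:cell}
Let $G=P_b-\frac13\ell\otimes\ell$ and $\Lambda\ge4/s$. There is a probability density $\phi$, equal to the square of a function in $C_c^\infty$, with the following property. Let $T\le1$ and $|Z(t)|\le\Lambda/4$, and let $z$ be a bounded solution on $[0,T]\times\supp\phi$ of
\begin{equation}\label{cell}
z=Z+K*(f\phi),\qquad f=-\Lambda e^\psi P_bz,\qquad\psi=\int_0^tz_3\,d\tau .
\end{equation}
Then $|\psi|\le\frac12$ and $|\int f\phi\,dy+GZ|\le s|Z|$.
\end{lemma}

\begin{proof}
By symmetry, $\mathcal M(\ell\otimes\ell+hP_\ell)$ is a positive multiple of $I+\beta(h)\ell\otimes\ell$. Here $\beta(1)=0$, and $\beta(0+)=1$ by \eqref{needle}. So there is $A$ with $\mathcal M:=\mathcal M(A)=I+\frac12\ell\otimes\ell$. This matrix commutes with $P_b$, and $\mathcal M^{-1}P_b=G$. Let $\phi$ be proportional to $\phi_0((|A^{-1}y|-1)/r)^2$, where $\phi_0$ is a bump function. As $r\to0$, the measures $\phi\,dy$ are uniformly regular. They are averages of dilates of $\mu_A$, so \eqref{ober} gives $K*\phi=\mathcal M+o(1)$ on $\supp\phi$.

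We compare with the spatially constant solution
\[
\hat z=Z+\mathcal M\hat f,\qquad\hat f=-\Lambda e^{\hat\psi}P_b\hat z,\qquad\hat\psi=\int_0^t\hat z_3\,d\tau .
\]
As $\mathcal M\ge I$, we have $|\hat f|\le|Z|$. Thus $|\partial_te^{\hat\psi}|\le\frac14$ and $|\hat\psi|\le\frac13$. Moreover, $\hat f+GZ=G\hat z$, and $|G\hat z|\le2|Z|/\Lambda\le s|Z|/2$.

As long as $|\psi|\le1$, the difference $u:=z-\hat z$ satisfies $u+K*(g\phi)=U$, where $g:=\Lambda e^\psi P_bu$ and
\[
\|U\|_\infty\le C\big(\|\psi-\hat\psi\|_\infty+o(1)\big)|Z| .
\]
The norms are taken on $\supp\phi$, and the constants do not depend on $r$. Testing with $g\phi$ and using the positivity of $K$, we get $\|g\|_{L^2(\phi)}\le C\|U\|_\infty$. By regularity,
\[
|K*(g\phi)|\le Ch\|g\|_\infty+h^{-1}\|g\|_{L^1(\phi)}\qquad\text{for every }h>0 .
\]
A small $h$ gives $\|u\|_\infty\le C\|U\|_\infty$. By Gronwall's lemma, $\|\psi-\hat\psi\|_\infty=o(1)$ and $\|u\|_\infty=o(1)|Z|$, uniformly in $Z$. It suffices to take $r$ small.
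\end{proof}

\begin{lemma}\label{lem:brink}
Let $N(t,x)$ be a symmetric matrix with $0\le N\le C_4d^{-2}$, which vanishes at each time outside a set of measure $C_4d^3$. If $w$ is bounded and $w=-\cS(N(Z+w))$, then $\|w\|_{L^\infty}\le C(C_4)\|Z\|_{L^\infty}$.
\end{lemma}

\begin{proof}
By scaling we may take $d=1$, on a time interval of arbitrary length. Let $g:=-N(Z+w)$, $n(t):=\|g(t)\|_{L^2}$ and $k(t):=\min\{t^{-3/4},t^{-3/2}\}$. Then $\|w(t)\|_{L^\infty}\le Ck*n(t)$. For $w_\epsilon:=e^{-\epsilon t}\cS(e^{\epsilon t}g)$ we have
\[
\int_0^{t_0}e^{2\epsilon t}\!\int g\cdot w_\epsilon\,dx\,dt\ge0,\qquad\|(w-w_\epsilon)(t)\|_{L^\infty}\le Ck_\epsilon*n(t),\qquad k_\epsilon:=(1-e^{-\epsilon t})k .
\]
Set $\|n\|_*^2:=\sup_{t_0}\int_0^{t_0}e^{-2\epsilon(t_0-t)}n^2\,dt$. From $|g|^2\le-C_4\,g\cdot(Z+w)$ and Minkowski's inequality,
\[
\|n\|_*\le C\epsilon^{-1/2}\|Z\|_{L^\infty}+C\|k_\epsilon\|_{L^1}\|n\|_* .
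\]
We fix $\epsilon$ so small that the last term is absorbed. Splitting $k*n$ at a time lag $\tau$ gives
\[
\|w\|_{L^\infty}\le C\tau^{1/4}\big(\|Z\|_{L^\infty}+\|w\|_{L^\infty}\big)+C_\tau\|n\|_* ,
\]
and we take $\tau$ small.
\end{proof}

\subsection{Appendix C: The linear Maxwell-Ohm system}

\begin{lemma}\label{lem:wkb}
Let $F_0\in C_c^\infty$.
\begin{enumerate}
\item[\textnormal{(}i\textnormal{)}] If $v^\lambda$ is uniformly bounded and converges as in Proposition \ref{prop:ref}-$(i)$, then $F[v^\lambda]\to F[v]$ and $\cL[v^\lambda]\to\cL[v]$ in $C_tL^2$.
\item[\textnormal{(}ii\textnormal{)}] Given a wave with density $\rho$ and force $Qf$, put $b':=Qb$ and
\[
F_0^\Omega:=\operatorname{Re}\frac1{i\Omega}\Big(\nabla\times\big(ae^{i\Omega\omega\cdot x}\,b'\times\omega\big),\ -\nabla\times\big(ae^{i\Omega\omega\cdot x}\,b'\big)\Big).
\]
As $\Omega\to\infty$, we have $(\frac12|F_0^\Omega|^2,E_0^\Omega\times B_0^\Omega)\rightharpoonup(1,\omega)\rho(0)$. Adding $F_0^\Omega$ to $F_0$ changes $\cL[v](t)$ by $Qf+o(1)$ in $H^{-1/4}$, and changes $|F[v](t)|^2$ by $2\rho+o(1)$ weakly in $L^1$. This holds uniformly in $t$ and for $v$ in bounded subsets of $\cX$.
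\end{enumerate}
\end{lemma}

\begin{proof}
Write the system as $\partial_tF+\mathbb A(\nabla)F=\mathbb V(v)F$, where $\mathbb V(v)F:=(-E-v\times B,0)$. In both parts, multiplication by the velocity is uniformly bounded on $L^2$ and on $H^1$. So the solution with datum $F_0$ is bounded in $H^1$, and it is supported in a fixed ball.

For $(i)$, the $L^2$ estimate of the difference has the source $(v^\lambda-v)\times B[v]$, which tends to zero in $C_tL^2$. By interpolation, the fields converge in $C_tL^5$ and the velocities in $C_tL^{10}_{\mathrm{loc}}$. This gives the claim.

For $(ii)$, the first assertion is immediate. Let $\varphi:=\omega\cdot x-t$, and write the solution with datum $F_0^\Omega$ as $\operatorname{Re}(e^{i\Omega\varphi}W)$. Then
\[
\partial_tW+\mathbb A(\nabla)W+i\Omega(\mathbb A(\omega)-I)W=\mathbb V(v)W,\qquad W(0)=a\,\mathsf r_{b'}+O(\Omega^{-1}),
\]
where $\mathsf r_{b'}:=(b'\times\omega,b')$. Hence $W$ is bounded in $H^1$ uniformly in $\Omega$. The kernel of $\mathbb A(\omega)-I$ is $\{\mathsf r_{b''}:b''\perp\omega\}$, and
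\[
\mathsf r_{b'}\cdot\mathsf r_{b''}=2b'\cdot b'',\qquad\mathbb A(\xi)\mathsf r_{b'}\cdot\mathsf r_{b''}=2(\xi\cdot\omega)\,b'\cdot b'',\qquad\mathbb V(v)\mathsf r_{b'}\cdot\mathsf r_{b''}=(v\cdot\omega-1)\,b'\cdot b'' .
\]
Let $\mathsf a$ solve $(\partial_t+\omega\cdot\nabla)\mathsf a=\frac12(v\cdot\omega-1)\mathsf a$ with $\mathsf a(0)=a$, so that $\rho=\frac12\mathsf a^2$. Then
\[
(\partial_t+\mathbb A(\nabla)-\mathbb V(v))(\mathsf a\,\mathsf r_{b'})=(\mathbb A(\omega)-I)W_1
\]
for some $W_1$. If $v$ is smooth, $\mathsf a\,\mathsf r_{b'}+i\Omega^{-1}W_1$ solves the equation up to $O(\Omega^{-1})$. Bounded sets of $\cX$ are approximated uniformly by mollification, and both $W$ and $\mathsf a$ are Lipschitz functions of $v$ from $L^\infty$ to $C_tL^2$. Therefore $W\to\mathsf a\,\mathsf r_{b'}$ in $C_tL^2$, hence in $C_tL^5$, uniformly in $v$.

The Lorentz force of $\mathsf a\,\mathsf r_{b'}\cos\Omega\varphi$ is $-\mathsf a^2\cos^2(\Omega\varphi)P_{b'}(v-\omega)$, whose mean is $Qf$. Up to $o(1)$ in $L^2$, the remaining terms in the change of $\cL[v]$ are products of $e^{\pm i\Omega\varphi}$ or $e^{\pm2i\Omega\varphi}$ with functions in a compact subset of $L^2$. They tend to zero in $H^{-1/4}$. The same expansion applies to $|F|^2$.
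\end{proof}

\subsection{Appendix D: The energy balance on a hyperplane}

\begin{lemma}\label{lem:trace}
Let $v\in L^\infty_tL^2_x\cap L^2_tH^1_x$ solve the Navier-Stokes equations with a force $\mathfrak f=\mathfrak f_t\,dt$, where the total variation $\|\mathfrak f_t\|$ belongs to $L^2_t$, and with $\pi=(-\Delta)^{-1}\dv(v\cdot\nabla v-\mathfrak f)$. Assume that $\mathfrak w=\mathfrak w(v,\pi)$ is a Radon measure. Let $\varsigma:=\mathcal H^2dt$ on a hyperplane $\Sigma=\{\omega\cdot x-t=\mathrm{const}\}$. Then the absolutely continuous parts satisfy $\frac{d\mathfrak w}{d\varsigma}=v\cdot\frac{d\mathfrak f}{d\varsigma}$.
\end{lemma}

\begin{proof}
Write $\pi=\pi'+\pi''$, where $\pi''$ is the part due to $\mathfrak f$. Recall that $\pi'\in L^{5/3}$ and $\nabla\pi'\in L^{5/4}$. For $(t_0,x_0)\in\Sigma$, let $\mathcal Q_r:=\{|t-t_0|<r^2\}\times B_r(x_0)$, so that $\varsigma(\mathcal Q_r)\approx r^4$. We choose a $\varsigma$-Lebesgue point of $\mathfrak w$, of $\mathfrak f$ and of the trace of $v$, at which moreover
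\begin{equation}\label{generic}
\int_{\mathcal Q_r}|\nabla v|^2+|v|^{10/3}+|\pi'|^{5/3}+|\nabla\pi'|^{5/4}\,dx\,dt=o(r^4).
\end{equation}
Almost every point has these properties.
\begin{enumerate}
\item[1.] We first estimate $\pi''$. From the size of its kernel, there is $c''(t)$ with
\[
\|\pi''(t)-c''(t)\|_{L^{3/2,\infty}(B_r(x_0))}\le CN_r(t,x_0),\qquad N_r(t,x_0):=\int\Big(1+\frac{|y-x_0|}r\Big)^{-3}d|\mathfrak f_t|(y).
\]
We claim that $\Theta_r:=r^{-4}\int_{|t-t_0|<r^2}N_r(t,x_0)^{4/3}dt$ tends to zero in $\varsigma$-measure. Note that $\int N_r\,d\mathcal H^2\le Cr^2\|\mathfrak f_t\|$ on every plane. We treat the two parts of $|\mathfrak f|$ separately. For the part which is absolutely continuous with respect to $\varsigma$, we have $\sup_{x_0}N_r\to0$ for almost every $t$. So $\Theta_r\to0$ in $L^1(\varsigma)$ by dominated convergence. For the singular part we use $N_r^{4/3}\le\|\mathfrak f_t\|^{1/3}N_r$. This bounds $\Theta_r$ by a local average of a finite $\varsigma$-singular measure, which tends to zero in measure. Thus, along a sequence $r\to0$ and at almost every point,
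\[
\|\pi''-c''\|_{L^{4/3}_tL^{3/2,\infty}_x(\mathcal Q_r)}=o(r^3).
\]

\item[2.] Let $\Phi=\theta(t)\psi(x)$ be a standard cutoff for $\mathcal Q_r$. As in \cite{GS}, let $U(t)$ be the mean of $v(t)$ with weight $\psi^2$, and put $u:=v-U$. Let $c'(t)$ be the mean of $\pi'(t)$ on $B_r(x_0)$. By \eqref{generic} and Poincar\'e's inequality, we have on $\mathcal Q_r$
\[
\|u\|_{L^2}=o(r^3),\quad\|(u,v)\|_{L^{10/3}}=o(r^{6/5}),\quad\|\pi'-c'\|_{L^{5/4}}=o(r^{21/5}),\quad\|\pi'-c'\|_{L^{5/3}}=o(r^{12/5}).
\]
By interpolation, $|u||v|$ and $\pi'-c'$ are $o(r^{33/10})$ in $L^{10/7}(\mathcal Q_r)$. Testing the momentum equation with $\psi^2$ now shows that the total variation of $U$ on $\{|t-t_0|<r^2\}$ is $O(r^{1/2})$. By the trace inequality, the time average of $U$ tends to the value $v(t_0,x_0)$ of the trace. So $U\to v(t_0,x_0)$ uniformly.

\item[3.] The definition of $\mathfrak w$ and the momentum equation give
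\begin{align*}
\frac12\frac d{dt}\int|u|^2\psi^2dx+\int|\nabla v|^2\psi^2dx&=\langle\mathfrak w-U\cdot\mathfrak f,\psi^2\rangle+\frac12\int|u|^2(\Delta\psi^2+v\cdot\nabla\psi^2)\,dx\\
&\quad+\int(\pi-c'-c'')\,u\cdot\nabla\psi^2\,dx .
\end{align*}
Multiply by $\theta^2$ and integrate in time. Let $\mathcal E:=\|\Phi u\|_{L^\infty_tL^2_x}^2+\|\nabla(\Phi u)\|_{L^2_{t,x}}^2$. The norms of $\Phi u$ in $L^{10/3}_{t,x}$ and $L^4_tL^{3,1}_x$ are at most $C\mathcal E^{1/2}$. By Items 1 and 2, the cubic and pressure terms are $o(r^2)\mathcal E^{1/2}$, and the quadratic space-time integrals are $o(r^4)$. The measure term is $O(r^4)$. Hence $\mathcal E=O(r^4)$, and then $\langle\mathfrak w-U\cdot\mathfrak f,\Phi^2\rangle=o(r^4)$. Dividing by $\int\Phi^2d\varsigma\approx r^4$ finishes the proof.\qedhere
\end{enumerate}
\end{proof}

\end{document}
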